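\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\XX}{\overline{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cl}{cl}

\title[Random quotients of surface and 3-manifold groups]{Random quotients of surface and 3-manifold groups pass from cubulation to property $(\mathrm{T})$ at density $\frac14$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A random quotient of a hyperbolic group at density $d$ is obtained by killing about $|B_\ell|^d$ random elements of a large ball $B_\ell$. We prove that for $d>\frac14$ a random quotient of any non-elementary hyperbolic group has Kazhdan's property $(\mathrm{T})$ asymptotically almost surely (a.a.s.). For closed hyperbolic surfaces and 3-manifolds this is sharp: at every density $d<\frac14$, a random quotient of the fundamental group is a.a.s.\ hyperbolic and cocompactly cubulated, hence virtually special. The same dichotomy holds for every torsion-free non-elementary hyperbolic group acting geometrically on a CAT(0) cube complex whose hyperplanes have at most half of the growth rate of the complex. In these settings the threshold was known only to lie between $\frac1{41}$ and $\frac13$.

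The cubulation comes from walls that are built one relator at a time. In each relator we discard the edges that have already been joined to each other, and match the remaining ones antipodally.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the number of random relations that a hyperbolic group can absorb before it acquires Kazhdan's property $(\mathrm{T})$. We call an isometric action \emph{geometric} if it is proper and cocompact, and we call a group \emph{cubulated} if it acts geometrically on a CAT(0) cube complex. An infinite cubulated group does not have property $(\mathrm{T})$ \cite{NR}. A cubulated hyperbolic group is virtually special \cite{Agol}, and therefore residually finite and linear over $\mathbb{Z}$ \cite{HW}.

We use Gromov's density model \cite{Gro93} in the following form. Let $H$ be a non-elementary hyperbolic group acting geometrically on a proper geodesic space $X$ with a base point $o$. Put
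\[
|g|=\dist(o,go),\qquad B_\ell=\{g\in H:|g|\le \ell\},\qquad b=\lim_{\ell\to\infty}\tfrac1\ell\log|B_\ell|.
\]
A \emph{random quotient of $H$ at density $d\in(0,1)$} is the group $\Gamma=H/\langle\!\langle R\rangle\!\rangle$, where $R$ consists of $\lfloor e^{db\ell}\rfloor$ independent uniformly random elements of $B_\ell$. A property holds \emph{asymptotically almost surely (a.a.s.)} if its probability tends to $1$ as $\ell\to\infty$. For torsion-free $H$, the transition from infinite to finite quotients takes place at density $\frac12$; see \cite{Gro93,Oll04}.

Most of what is known about the transition to property $(\mathrm{T})$ concerns a free group with its standard word metric. There, a.a.s.,
\begin{enumerate}[label=(\roman*)]
\item $\Gamma$ is cubulated if $d<\frac16$ \cite{OW},
\item $\Gamma$ does not have property $(\mathrm{T})$ if $d<\frac3{14}$ \cite{OW,MP,Mon},
\item $\Gamma$ has property $(\mathrm{T})$ if $d>\frac14$ \cite{Opp}, improving the bound $\frac13$ of \cite{Zuk,KK}.
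\end{enumerate}
Ashcroft's preprint \cite{Ash14} extends (ii) to $d<\frac14$, although a gap in its argument is reported in \cite{KV}. In the related square model, property $(\mathrm{T})$ fails below density $\frac38$ \cite{Odr25} and holds above $\frac5{12}$, by a theorem of Orlef and Odrzyg\'o\'zd\'z \cite{OO}.

For other hyperbolic groups the known bounds are far apart. Ashcroft \cite{Ash13} proved property $(\mathrm{T})$ at densities above $\frac13$. In the other direction, suppose that $X$ is the 1-skeleton of a CAT(0) cube complex. Let $a$ be the largest exponential growth rate, with respect to $|\cdot|$, of a hyperplane stabiliser. Futer and Wise \cite{FW} showed that random quotients are cubulated when $d<\min\left(\frac1{41},\frac{b-a}{20b}\right)$. (These papers sample their relators in slightly different ways.) We prove the following.

\begin{thm}\label{thm:T}
Let $H$ be a non-elementary hyperbolic group acting geometrically on a proper geodesic space. If $d>\frac14$, then a random quotient of $H$ at density $d$ has property $(\mathrm{T})$ a.a.s.
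\end{thm}

\begin{thm}\label{thm:cub}
Let $H$ be a torsion-free non-elementary hyperbolic group acting geometrically on a CAT(0) cube complex with 1-skeleton $X$. If
\[
d<d_0=\min\left(\frac14,\ \frac{b-a}{2b}\right),
\]
then a random quotient of $H$ at density $d$ is a.a.s.\ non-elementary hyperbolic and cubulated.
\end{thm}

\begin{cor}\label{cor:sharp}
If $a\le \frac b2$ in Theorem~\ref{thm:cub}, then $\frac14$ is the threshold density both for cubulation and for property $(\mathrm{T})$.
\end{cor}

The corollary applies whenever the hyperplane stabilisers are cyclic or trivial, so it includes the free groups. Its condition is meant to allow much larger hyperplanes, as in the next application.

\subsection{Application to hyperbolic manifolds}
The metric of a closed hyperbolic surface or 3-manifold can be approximated by cubical metrics \cite{FW,BR}. In dimension 3 the ratio $a/b$ of the approximations tends to exactly $\frac12$. In Section~\ref{sec:mfd} we deduce the following.

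\begin{thm}\label{thm:mfd}
Let $H$ be the fundamental group of a closed hyperbolic manifold of dimension $n\in\{2,3\}$, acting on $X=\mathbb{H}^n$. A random quotient of $H$ at density $d$ a.a.s.
\begin{enumerate}[label=(\roman*)]
\item is non-elementary hyperbolic, cubulated and virtually special if $d<\frac14$,
\item has property $(\mathrm{T})$ if $d>\frac14$.
\end{enumerate}
\end{thm}

We do not determine the threshold when $a>\frac b2$, and we do not treat $d=\frac14$.

\subsection{Plan of the article and the main ideas}
Section~\ref{sec:prelim} collects standard facts and notation.

Section~\ref{sec:T} contains the proof of Theorem~\ref{thm:T}. A large part of $R$ can be regarded as a sample of random words over the alphabet $B_L$, where $L$ is a large constant. As in Oppenheim's proof for free groups \cite{Opp}, we cut these words into four parts and test a harmonic cocycle on them. We then conclude by comparing displacements along the two halves of a word, in the spirit of \cite{Gro03,Sil}.

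Sections~\ref{sec:geom}--\ref{sec:count} prove Theorem~\ref{thm:cub}. The outcome of Section~\ref{sec:geom} is that, below density $d_0$, there is no bounded family of relator cells in which every cell has half of its boundary running along the other cells or along hyperplanes. This is a relative version of the inequalities of Ollivier \cite{Oll04} and Odrzyg\'o\'zd\'z \cite{Odr14}. In Section~\ref{sec:tracks} we deduce that a path which follows hyperplanes and crosses \emph{distinct} cells through their middles is a quasi-geodesic.

The walls are built in Section~\ref{sec:walls}. Following \cite{OW,Wise}, one would like to join the hyperplanes that cross a cell at antipodal edges. At densities near $\frac14$ such a wall can return to a cell that it has already crossed. In \cite{MP,Mon,Odr25} this is repaired by bending the walls in small clusters of cells. We let the wall return, and we do not continue it through the cell. Two edges of a cell that are already joined from outside are discarded, and the remaining edges are matched antipodally among themselves. This makes the matching in one cell depend on the matchings in others. However, a discarded edge almost always runs along another cell. For this reason the result of Section~\ref{sec:geom} still applies, and it shows that the dependence is never circular.

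The only probabilistic input to the cubulation is Lemma~\ref{lem:overlap}, whose proof is postponed to Section~\ref{sec:count}.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Hyperbolic spaces}
We use tree approximation, the stability of quasi-geodesics and the local-to-global principle for quasi-geodesics without further comment; see \cite{CDP}. We also need the following facts, in which $C$ depends only on the action of $H$ on $X$.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $C^{-1}e^{bt}\le |B_t|\le Ce^{bt}$ for all $t\ge0$ \cite{Coo}.
\item\label{H2} The intersection of balls $B(x,s)\cap B(y,t)$, if non-empty, lies in a ball of radius $\frac12(s+t-\dist(x,y))+C$.
\item\label{H3} Suppose that $H$ is torsion-free and $X$ is a graph. Let $\lambda(g)$ be the least displacement of a vertex under $g$. For $g\ne1$, an \emph{axis} $A_g$ is the union of the $\langle g\rangle$-translates of a geodesic $[x,gx]$ of length $\lambda(g)$. Its subpaths of length at most $\lambda(g)$ are geodesic. Axes are uniform quasi-geodesics, and for every $z\in X$,
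\[
\dist(z,gz)\ge\lambda(g)+2\dist(z,A_g)-C,\qquad \dist(z,A_g)\le (g^{-1}z\,|\,gz)_z+C.
\]
\end{enumerate}
Here $(\cdot\,|\,\cdot)_z$ is the Gromov product. The constants in \ref{H3} are uniform because they depend only on the hyperbolicity constant when $\lambda(g)$ is large, and the other elements form finitely many conjugacy classes.

\begin{thm}[Gromov; see \cite{Pap} and {\cite[Appendix A]{Oll04}}]\label{thm:CH}
For every $C$ there are $K$ and $C'$ with the following property. Let $Z$ be a simply connected 2-complex whose faces have at most three sides. If every edge loop of area at most $K$ has area at most $C$ times its length, then every edge loop has area at most $C'$ times its length, and the 1-skeleton of $Z$ is $C'$-hyperbolic.
\end{thm}

\subsection{Walls}
A \emph{wall} in a connected graph is the set of all edges joining some set of vertices to its complement. It \emph{separates} two vertices if they lie on different sides.

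\begin{thm}[\cite{Sag}; see \cite{HrW}]\label{thm:Sageev}
Let a hyperbolic group $\Gamma$ act geometrically on a connected graph whose edges are partitioned $\Gamma$-invariantly into quasi-convex walls. Suppose that the number of walls separating two vertices tends to infinity with their distance. Then $\Gamma$ is cubulated.
\end{thm}

\subsection{General notation}
Constants never depend on $\ell$. The word \emph{bounded} and the symbol $O(1)$ refer to bounds that may depend on all the parameters fixed so far. In Sections~\ref{sec:geom}--\ref{sec:count}, each statement about $R$ or $\Gamma$ is asserted to hold a.a.s., once its parameters have been fixed. Only finitely many values of the parameters are used in the end.

The length of an edge path $\gamma$ is $|\gamma|$. A \emph{position} of $\gamma$ is one of its $|\gamma|$ consecutive edges, so that an edge traversed twice gives two positions. Distances between positions are measured between midpoints.

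\section{Property $(\mathrm{T})$ for random quotients}\label{sec:T}

Theorem~\ref{thm:T} follows from a criterion for random words and a lemma that lets us find such words in $R$.

\begin{prop}\label{prop:words}
Let $S$ be a finite symmetric generating set of a group $H$. Let $w_1,\dots,w_n$ be independent uniformly random words in $S^k$, where $n\ge k^{11}|S|^{k/4+1}$. With probability tending to $1$ as $k\to\infty$, every quotient of $H$ in which all but at most $n/k^3$ of the words $w_i$ are trivial has property $(\mathrm{T})$.
\end{prop}

\begin{lem}\label{lem:fibres}
In the setting of Theorem~\ref{thm:T}, there is a constant $C$ with the following property. For all $L$ and $k$ there is a set $\cG\subseteq (B_L)^k$ of proportion at least $1-e^{-k}$ such that each element of $H$ is the product of at most $e^{Ck}$ words in $\cG$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:T}, using Proposition~\ref{prop:words} and Lemma~\ref{lem:fibres}]
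Fix a large $L$, and let $S=B_L$, $k=\lfloor \ell/L\rfloor$ and $q=\lceil e^{Ck}\rceil$. The product of any word in $S^k$ lies in $B_\ell$. For each sampled relator $r$, choose $j\in\{1,\dots,q\}$ uniformly at random, and output the $j$-th word in $\cG$ with product $r$, if there is one. Each word in $\cG$ is output with probability $1/(q|B_\ell|)$. So, given their number, the outputs are independent and uniform in $\cG$.

By \ref{H1} and the concentration of the binomial distribution, there are a.a.s.\ at least $e^{(dbL-C')k}$ outputs, where $C'$ does not depend on $L$. Since $d>\frac14$ and $L$ is large, this exceeds $n=\lceil k^{11}|S|^{k/4+1}\rceil$. We can therefore couple $R$ with $n$ independent uniform words in $S^k$, so that a.a.s.\ all those lying in $\cG$ are outputs, and hence are trivial in $\Gamma$. By Markov's inequality, a.a.s.\ at most $n/k^3$ of the words lie outside $\cG$. Now apply Proposition~\ref{prop:words}.
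\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:words}]
Let $m=\lfloor k/4\rfloor+1$. Cut each word in $S^k$ at the same places as $u_1u_2u_3u_4$, where $u_1,u_2$ have length $m$ and $u_3,u_4$ have length at most $m$. Write $\mathbb{E}$ for the average over $S^k$ and $\widehat{\mathbb{E}}$ for the average over $w_1,\dots,w_n$.

Let $i\in\{1,3\}$. For fixed functions $\phi,\psi$ with values $\pm1$, Hoeffding's inequality shows that
\[
\big|(\widehat{\mathbb{E}}-\mathbb{E})\,\phi(u_i)\psi(u_{i+1})\big|\le k^{-5}
\]
fails with probability at most $2\exp(-nk^{-10}/2)$. There are at most $4^{|S|^m}$ pairs $\phi,\psi$, so with probability tending to $1$ the bound holds for all of them. Grothendieck's inequality then gives
\begin{equation}\label{eq:groth}
\big|(\widehat{\mathbb{E}}-\mathbb{E})\langle\Phi(u_i),\Psi(u_{i+1})\rangle\big|\le 2k^{-5}\max\|\Phi\|\max\|\Psi\|
\end{equation}
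for all functions $\Phi,\Psi$ with values in any real Hilbert space.

Suppose that a quotient as in the statement does not have property $(\mathrm{T})$. Then some orthogonal representation of it has a non-zero cocycle $c$ that is \emph{harmonic}, meaning that $\sum_{s\in S}c(s)=0$ (see \cite{KS,Sha} and \cite[Section 3]{LP}). Normalise the average of $\|c(s)\|^2$ over $S$ to be $1$. By induction, the average of $\|c(u)\|^2$ over $u\in S^j$ equals $j$. Also $\|c(u)\|^2\le |S|j^2$ for each such $u$.

We have $\|c(uv)\|^2=\|c(u^{-1})-c(v)\|^2=\langle\Phi(u),\Psi(v)\rangle$, where
\[
\Phi(u)=\big(\|c(u^{-1})\|^2,\,1,\,-2c(u^{-1})\big),\qquad \Psi(v)=\big(1,\,\|c(v)\|^2,\,c(v)\big).
\]
These vectors have norm $O(k^2)$, so \eqref{eq:groth} gives
\[
\widehat{\mathbb{E}}\|c(u_1u_2)\|^2=2m+O(1/k),\qquad \widehat{\mathbb{E}}\|c(u_3u_4)\|^2=k-2m+O(1/k).
\]
For a trivial word, $\|c(u_1u_2)\|=\|c(u_3u_4)\|$. The other words contribute $O(1/k)$ to each average. Hence $4m-k=O(1/k)$, with a constant depending only on $|S|$. This contradicts $4m-k\ge1$.
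\end{proof}

Lemma~\ref{lem:fibres} reflects the fact that the random walk on large balls has almost maximal entropy; compare \cite{GMM}.

\begin{proof}[Proof of Lemma~\ref{lem:fibres}]
For a word $(s_1,\dots,s_k)$, put $g_i=s_1\cdots s_i$ and $t_i=\lceil |g_{i-1}|+L-|g_i|\rceil\ge0$. In this proof no constant depends on $L$ or $k$.

Given $g_{i-1}$, the condition $t_i\ge t$ confines $g_io$ to a ball of radius $L-\frac t2+O(1)$, by \ref{H2}. By \ref{H1}, this has conditional probability $O(e^{-bt/2})$. So the conditional expectation of $e^{bt_i/4}$ is bounded. Consequently, for some $C_1$, the set $\cG$ of words with $\sum t_i\le C_1k$ has proportion at least $1-e^{-k}$.

Given $g_i$ and $t_i$, the point $g_{i-1}o$ lies in $B(g_io,L)\cap B(o,|g_i|-L+t_i)$. By \ref{H2}, this leaves $O(e^{bt_i/2})$ choices for $g_{i-1}$. At most $2^{(C_1+1)k}$ sequences $(t_i)$ occur in $\cG$, so at most $e^{Ck}$ words in $\cG$ have a given product $g_k$.
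\end{proof}

\section{Geometry of the quotient below density $d_0$}\label{sec:geom}

\subsection{Passing to conjugacy classes}
Until the end of Section~\ref{sec:count}, $H$ and $X$ are as in Theorem~\ref{thm:cub}, and $\ell$ is an integer. We subdivide the cube complex once, which changes neither densities nor $a/b$. Now $H$ preserves the bipartition of $X$, so every $\lambda(g)$ is even. In each conjugacy class we fix an element $r$ and a geodesic $p_r$ of length $\lambda(r)$ from a vertex $x_r$ to $rx_r$, with $x_r$ in a fixed finite set. We identify the class with $r$, and we put
\[
\beta(r)=\tfrac12\lambda(r)-\left(\tfrac12-d\right)\ell .
\]

\begin{thm}\label{thm:general}
Let $0<d<d_0$. Let $R$ be a random set of conjugacy classes $r$ with $\lambda(r)\le\ell$, such that for all distinct classes $r_1,\dots,r_k$,
\begin{equation}\label{eq:spread}
\mathbb{P}(r_1,\dots,r_k\in R)\le\prod_{i=1}^k e^{-b(\lambda(r_i)-\beta(r_i))}.
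\end{equation}
Then $\Gamma=H/\langle\!\langle R\rangle\!\rangle$ is a.a.s.\ non-elementary hyperbolic and cubulated.
\end{thm}

\begin{cor}\label{cor:subset}
Let $d+\theta<d_0$, and let $\Omega_\ell\subseteq B_\ell$ satisfy $|\Omega_\ell|\ge e^{(1-\theta)b\ell}$. The quotient of $H$ by at most $e^{db\ell}$ independent uniform elements of $\Omega_\ell$ is a.a.s.\ non-elementary hyperbolic and cubulated.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:subset} and Theorem~\ref{thm:cub}, using Theorem~\ref{thm:general}]
Let $r\neq 1$ and $uru^{-1}\in B_\ell$. By \ref{H3}, after multiplying $u$ on the right by a power of $r$, some vertex of $up_r$ lies within $\frac12(\ell-\lambda(r))+O(1)$ of $o$. So $r$ has $O(\ell e^{b(\ell-\lambda(r))/2})$ conjugates in $B_\ell$. A union bound now gives \eqref{eq:spread} for large $\ell$, with $d$ replaced by any number in $(d+\theta,d_0)$. Theorem~\ref{thm:cub} is the case $\Omega_\ell=B_\ell$.
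\end{proof}

We turn to Theorem~\ref{thm:general}. Fix $\kappa$ and $\eps>0$ with
\[
2d<\kappa<\min\left(\tfrac12,\,1-\tfrac ab\right),\qquad 20\eps=\tfrac12-\tfrac d\kappa .
\]
Note that $1-2d\ge\frac12+20\eps$. Fix also a quasi-convex free subgroup $F<H$ of rank 2 with growth rate less than $\frac b2$; high powers of two independent elements generate one. It will serve only to show that $\Gamma$ is non-elementary. Let $\cC$ consist of the carriers of the hyperplanes and of the translates of a neighbourhood of $Fo$ that contains all geodesics between points of $Fo$. This is a locally finite $H$-invariant family of uniformly quasi-convex sets. Each of them has $O(e^{(1-\kappa)bt})$ vertices in any ball of radius $t$.

\begin{lem}\label{lem:overlap}
Fix $E$ and $\eta>0$. Let $r_1,\dots,r_k\in R$ be distinct, with $k\le E$, and write $p_i=p_{r_i}$. Let $T\subseteq H$ and $\cC_0\subseteq\cC$ have at most $E$ elements. Call the position $t$ of $p_i$ \emph{repeated} if $\dist(p_i(t),hp_j(u))\le E$ for some $h\in T$ and some position $u$ of $p_j$, where
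\[
\text{either}\quad j<i,\qquad\text{or}\quad j=i,\ h\ne1\text{ and }u\le t+E.
\]
Let $\rho_i$ be the number of repeated positions of $p_i$. Let $\omega_i$ be the number of its other positions that lie within $E$ of a member of $\cC_0$. Then, for all $E\ge m_1\ge\dots\ge m_k\ge1$,
\[
\sum_i m_i(\rho_i+\kappa\omega_i)\le\sum_i m_i\beta(r_i)+\eta\ell .
\]
\end{lem}

The lemma holds a.a.s.\ for all choices of its data simultaneously, and we prove it in Section~\ref{sec:count}. We always apply it to a list of relators with repetitions, ordered by decreasing multiplicity $m_i$, as in \cite{Oll04}. The case $k=1$ shows that $\frac\ell2\le\lambda(r)\le\ell$ for $r\in R$. As $\beta(r)\le d\lambda(r)$, it follows that
\begin{equation}\label{eq:beta}
\beta(r)/\kappa\le\tfrac12\lambda(r)-10\eps\ell .
\end{equation}

\subsection{Fillings}
Let $N=\langle\!\langle R\rangle\!\rangle$ and $\XX=X/N$. The group $\Gamma$ acts geometrically on the graph $\XX$. A \emph{cell} is a pair $f=(gN,r)\in\Gamma\times R$. We regard it as the closed path in $\XX$ to which $gp_r$ projects, and we write $\lambda(f)=\lambda(r)$ and $\beta(f)=\beta(r)$. An \emph{arc} is a subpath of this cycle. A \emph{side} is the projection of a geodesic of $X$ of length at most $\ell$, and a \emph{polygon} is a closed concatenation of sides.

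\begin{defin}
An \emph{$(E,\eta)$-filling} of a polygon $c$ is a list of oriented cells $f_1,\dots,f_k$, possibly with repetitions, together with a pairing of all but at most $\eta\ell$ of the positions of $c,f_1,\dots,f_k$, such that the following hold.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The pairing is a union of at most $E$ \emph{bands}. A band pairs two subpaths of sides or of listed cells, reversing the orientation. It comes with lifts of the two subpaths to $X$ in which paired positions are at distance at most $E$.
\item\label{F2} If a band joins listed cells with the same relator $r$, and its lifts are taken in $gp_r$ and $g'p_r$, then $g\ne g'$.
\item\label{F3} $(1-2d)\ell k\le|c|+\eta\ell$. If $k=0$, then $c$ lifts to a closed path in $X$.
\end{enumerate}
\end{defin}

\begin{prop}\label{prop:fill}
There is a constant $\delta_0$ such that $\XX$ is $\delta_0\ell$-hyperbolic. For all $M$ and $\eta>0$ there is $E$ such that every polygon with at most $M$ sides has an $(E,\eta)$-filling.
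\end{prop}

\begin{proof}
Let $P$ be the 2-skeleton of the Rips complex of $X$ with parameter $\ell$. For large $\ell$ it satisfies a linear isoperimetric inequality with a constant independent of $\ell$. The endpoints of $gp_r$ span an edge of $P$, which becomes a loop in $P/N$. Attach a monogon along this loop for every cell. The resulting complex $Z$ is simply connected, and each polygon defines an edge loop in $Z$. We allow degenerate triangles, so all diagrams can be taken to be discs. We may assume that $\eta$ is small.

\emph{Step 1: a polygon $c$ bounding a diagram with at most $m$ faces has an $(E,\eta)$-filling, where $E$ depends only on $m$ and $\eta$.} Remove the interiors of the monogons, leaving a planar surface. Represent its boundary edges by the sides of $c$ and by the cells, and its other edges by arbitrary geodesics. Each triangle lifts to a geodesic triangle in $X$. As $X$ is bipartite, the comparison tripod pairs the positions of this triangle, and paired positions are uniformly close. These pairings fit together into disjoint curves in the surface, which we call \emph{leaves}. The leaves that meet the boundary pair up the boundary positions.

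Put $\eta'=\eta/3$. There are at most $3m\ell$ positions in all, so at most $3m\ell/n$ leaves meet more than $n$ of them. Discard these leaves, with $n$ so large that at most $\frac12\eta'\ell$ boundary positions are lost. The remaining leaves follow boundedly many sequences of edges, and those following one sequence form a band. This gives \ref{F1}.

Suppose that a band violates \ref{F2}. If the two monogons have the same orientation, or coincide, then the band pairs positions $t,u$ of the geodesic $p_r$ with $t+u$ constant and $|t-u|$ bounded. It has bounded width, and we discard it. If the orientations are opposite, consider a regular neighbourhood of the two monogons and one leaf of the band. Its boundary represents a conjugate of $rr^{-1}$, so it lifts to a loop in $P$. After a bounded subdivision and simplicial approximation, we can replace the neighbourhood by boundedly many triangles. We then start again with two monogons fewer. This happens at most $m$ times, so all the constants stay bounded, and we obtain \ref{F2}.

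Let $T$ consist of the elements $(g^{-1}g')^{\pm1}$ given by the bands between listed cells. By \ref{F2}, every pair in such a band contains a repeated position. Lemma~\ref{lem:overlap} gives
\[
\frac12\Big(\sum\lambda(f_i)-|c|-\eta'\ell\Big)\le\sum\beta(f_i)+\eta'\ell,
\]
which is \ref{F3}.

\emph{Step 2: if such a polygon has $s$ sides, then its area is at most $Cs$, with $C$ independent of $m$.} By \ref{F3}, $k\le3s$. The computation above also shows that no non-empty set of monogons is joined by bands only to itself. So $k$ of the retained leaves connect all boundary components of the surface. Cutting along them gives a disc. Since the retained leaves have length $O(1)\le\ell$, its boundary lifts to a loop in $P$ with at most $s+10k$ edges. Filling this loop in $P$ proves the claim.

Theorem~\ref{thm:CH} now applies to $Z$. The distance in its 1-skeleton is $\lceil\dist_{\XX}/\ell\rceil$, which gives the first assertion. Every polygon with at most $M$ sides has bounded area, so Step 1 gives the second.
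\end{proof}

In particular, $\Gamma$ is hyperbolic. Applying \ref{F3} to polygons with one side, we see that
\begin{equation}\label{eq:girth}
\text{every closed path in $\XX$ of length at most $\left(\tfrac12+\eps\right)\ell$ lifts to a closed path in $X$.}
\end{equation}
Hence two positions of one cell at a bounded distance in $\XX$ are at the same distance along the cell.

\subsection{Covered cells}
A \emph{flat segment} is the projection of a geodesic of $X$ that lies in a member of $\cC$.

\begin{defin}
A set of positions of a cell $f$ is \emph{$E$-covered} by $Y\subseteq\XX$ if those of its positions that are not within $E$ of $Y$ lie in at most $E$ arcs, each of which has a lift in the $E$-neighbourhood of a member of $\cC$.
\end{defin}

\begin{lem}\label{lem:cover}
Let $c$ be a polygon made of flat segments, of arcs of pairwise distinct cells, and of further sides with union $Y$. Fix an $(E,\eta)$-filling, and let $\cF$ be the set of cells that carry one of the arcs or are listed in the filling. Each $f\in\cF$ has a set $I_f$ of positions, all but $2\eta\ell$ of which are $E$-covered by $Y$ and the other cells of $\cF$, as follows:
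\begin{itemize}
\item if $f$ carries no arc, then $I_f$ is the whole of $f$;
\item if $f$ carries an arc and is not listed, then $I_f$ is that arc;
\item if $f$ carries an arc and is listed, then $I_f$ is the complementary arc.
\end{itemize}
If $c$ has no flat segments, then these positions are within $E$ of $Y$ or of the other cells.
\end{lem}

\begin{proof}
Take $I_f$ in a listed copy of $f$ if there is one, and in $c$ otherwise. It suffices to show that only $O(1)$ of its positions are paired with an occurrence of $f$. By \eqref{eq:girth}, the two positions in such a pair are within $E$ of each other along $f$. Suppose that both are in listed copies, away from the initial vertex of $f$. Then \eqref{eq:girth} shows that their lifts lie in the same translate of $p_r$, contrary to \ref{F2}. Next, only $O(1)$ positions of the complementary arc are within $E$ of the arc. Finally, a band reverses orientation, so it pairs only $O(1)$ positions of the arc with nearby positions of the same arc.
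\end{proof}

\begin{prop}\label{prop:sparse}
Fix $E$ and $\eta>0$. Let $\cF$ be a set of at most $E$ cells, and let $Y$ be a union of at most $E$ paths, of total length $|Y|\le E\ell$.
\begin{enumerate}[label=(\alph*)]
\item Each cell has at most $|Y|+\eta\ell$ positions within $E$ of $Y$.
\item The cells of $\cF$ have in total at most $2\sum_{f\in\cF}\beta(f)+\eta\ell$ positions within $E$ of another cell of $\cF$.
\item If, for each $f\in\cF$, the set $Q_f$ of positions of $f$ is $E$-covered by $Y$ and the other cells of $\cF$, then
\[
\sum_{f\in\cF}|Q_f|\le\sum_{f\in\cF}\left(\tfrac12\lambda(f)-10\eps\ell\right)+|Y|+\eta\ell .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Cut the paths of $Y$ into blocks of a large constant length $B$, with one shorter block at the end of each path. Put $E_1=B+2E$. By \eqref{eq:girth}, a cell has at most $E_1+1$ positions within $E$ of a given block. This proves (a).

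Call a position of a cell in $\cF$ \emph{shared} if it is within $E_1$ of another cell of $\cF$. The unshared positions within $E$ of a given block all belong to one cell. So at most $|Y|+\frac12\eta\ell$ unshared positions are within $E$ of $Y$.

Choose a constant $B'$ much larger than $E_1$, and put $E_2=2B'+2E_1$. Let $T$ consist of the elements $g^{-1}g'$ such that $gp_r$ and $g'p_{r'}$ lift distinct cells of $\cF$ and come within $E_2$ of each other. If $r=r'$, such an element is non-trivial. The set $T$ is bounded: after cutting each $p_r$ into eight nearly equal parts, \eqref{eq:girth} allows at most one element for each pair of cells and each pair of parts. Let $\cC_0$ consist of the members of $\cC$ used to cover the sets $Q_f$, translated to the paths $p_r$. Apply Lemma~\ref{lem:overlap} with a parameter larger than $E_2$, $|T|$ and $|\cC_0|$. Let $\rho$ and $\omega$ be the resulting counts, summed over the cells of $\cF$. For any fixed $\eta'>0$ we get $\rho+\kappa\omega\le\sum\beta(f)+\eta'\ell$.

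Of two positions in distinct cells that are within $E_2$ of each other, at least one is repeated. Cut each cell into blocks of lengths between $B'$ and $2B'$. Let $t$ be a shared position that is not repeated, and choose a block of another cell within $E_1$ of it. Every position of that block is then repeated. The positions $t$ that choose a given block are within $E_2$ of each other, so they lie in one cell. Their number therefore exceeds the length of the block by at most $2E_1+1$. For large $B'$ it follows that there are at most $2\rho+\eta'\ell$ shared positions. This proves (b).

Since $\kappa\le\frac12$, we have $2\rho+\omega\le(\rho+\kappa\omega)/\kappa$. Now (c) follows from \eqref{eq:beta}.
\end{proof}

Say that a family $\cF$ of cells is \emph{$E$-supported on $Y$} if each $f\in\cF$ has a set of at least $\frac12\lambda(f)-\eps\ell$ positions that is $E$-covered by $Y$ and the other cells of $\cF$. By Proposition~\ref{prop:sparse}(c), every such family of bounded size satisfies
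\begin{equation}\label{eq:size}
9\eps\ell\,|\cF|\le|Y|+\eps\ell .
\end{equation}
This bound does not depend on $E$. In particular, no non-empty bounded family is supported on the empty set.

We use \eqref{eq:size} to define a closure, as one does for sparse random graphs \cite{ShSp}. Let $Y$ be a union of at most two paths with $|Y|\le M\ell$, and put $K=(M+1)/\eps$. The union of two $E$-supported families of size at most $K$ is $E$-supported, so it again has size at most $K$. Hence there is a largest such family, which we denote by $\cl_E(Y)$. It contains every $E$-supported family of bounded size. All its cells lie within $K\ell$ of $Y$, since otherwise a part of it would be supported on the empty set.

For a cell $f$, we define $\cl_E(f)$ in the same way, using only families that do not contain $f$.

\begin{lem}\label{lem:order}
If $f'\in\cl_E(f)$, then $|\cl_E(f')|<|\cl_E(f)|$.
\end{lem}

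\begin{proof}
If $f\in\cl_E(f')$, then $\cl_E(f)\cup\cl_E(f')$ is supported on the empty set, which is impossible. So this union omits $f$ and is $E$-supported on $f$. Thus $\cl_E(f')\subseteq\cl_E(f)\setminus\{f'\}$.
\end{proof}

\section{Tracks and hyperplanes}\label{sec:tracks}

\subsection{Tracks as quasi-geodesics}
The walls will be made of paths of the following kind.

\begin{defin}
An arc $\alpha$ of a cell $f$ is \emph{$E$-balanced} if there are
\begin{itemize}
\item a family $\cD\not\ni f$ of at most $E$ cells, which is $E$-supported on $f$, and
\item a set $A$ of positions of $f$, each within $E$ of a cell of $\cD$,
\end{itemize}
such that $A\cup\alpha$ and $A\cup(f\setminus\alpha)$ both have at least $\frac12\lambda(f)-\frac12\eps\ell$ positions. An \emph{$E$-track} is a path $\sigma_0\alpha_1\sigma_1\cdots\alpha_n\sigma_n$, where $n\ge0$, the $\sigma_i$ are flat segments and the $\alpha_i$ are $E$-balanced arcs of pairwise distinct cells.
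\end{defin}

Proposition~\ref{prop:sparse}(c), applied to $\cD\cup\{f\}$, gives $|A|\le\frac12\lambda(f)-9\eps\ell$. So a balanced arc has length at least $8\eps\ell$. Hence a track of length at most $M\ell$ can be divided into a number of sides that is bounded independently of $E$.

\begin{lem}\label{lem:track}
For all $M$ and $E$ there is $E'$ with the following property. Let $\tau$ be an $E$-track of length at most $M\ell$, and let $Y$ be a concatenation of at most $M$ sides joining its endpoints.
\begin{enumerate}[label=(\alph*)]
\item If $|Y|\le\eps\ell$, then $\tau$ is a single flat segment and $\tau\cup Y$ lifts to a closed path.
\item There is a family $\cF$ of at most $E'$ cells, which is $E'$-supported on $Y$ and contains the cells of $\tau$, such that
\[
|\tau|\le5\ell\,|\cF'|+4|Y'|+\ell .
\]
Here $\cF'$ consists of the cells of $\tau$ and the cells of $\cF$ that come within $E'$ of a flat segment of $\tau$. Likewise, $Y'$ consists of the sides of $Y$ that come within $E'$ of a flat segment of $\tau$.
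\end{enumerate}
\end{lem}

\begin{proof}
Take a filling of $\tau\cup Y$ with $\eta=\eps/8$. Let $\cF$ consist of the listed cells, the cells of $\tau$, and the cells in the families $\cD$ belonging to the arcs of $\tau$. By Lemma~\ref{lem:cover} and the definition of a balanced arc, $\cF$ is $E'$-supported on $Y$ for a suitable $E'$. If $|Y|\le\eps\ell$, then $\cF$ is empty by \eqref{eq:size}, and (a) follows from \ref{F3}.

Apply (a) to subtracks. It shows that two positions on flat segments of $\tau$ at a bounded distance in $\XX$ lie on the same segment, at the same distance along it. As bands reverse orientation, only $O(1)$ positions of flat segments are paired with each other. So all but $2\eta\ell$ of them are within $E'$ of $Y'$ or of a cell of $\cF'$. For the same reason, at most $4E'$ of them are within $E'$ of a given path of length $E'$. The flat segments therefore have total length at most $4(\ell|\cF'|+|Y'|)+\ell$. The arcs add at most $\ell|\cF'|$.
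\end{proof}

\begin{prop}\label{prop:qg}
There is a constant $C_0$ such that, for each fixed $E$, every $E$-track is a $(C_0,C_0\ell)$-quasi-geodesic in $\XX$. Lemma~\ref{lem:track}(a) holds for tracks of any length.
\end{prop}

\begin{proof}
Let $\tau$ be a track of length at most $M\ell$, and let $Y$ be a geodesic joining its endpoints. Lemma~\ref{lem:track}(b) and \eqref{eq:size} give $|\tau|\le C(|Y|+\ell)$, where $C$ depends only on $\eps$. A subpath of a track that is not contained in one arc becomes a track after removing at most $2\ell$ edges. So tracks are $M\ell$-local quasi-geodesics, with constants independent of $M$ and $E$. After rescaling by $1/\ell$, the space $\XX$ is $\delta_0$-hyperbolic. Choosing $M$ large in terms of $C$ and $\delta_0$ proves the first assertion, and the second follows from it.
\end{proof}

If $g\in F\cap N$, then a geodesic $[o,go]$ projects to a closed flat segment, so $g=1$. Thus $F$ embeds in $\Gamma$, and $\Gamma$ is non-elementary.

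\subsection{Paths crossing the same hyperplanes}
By a \emph{hyperplane of $\XX$} we mean an $N$-orbit of hyperplanes of the cube complex. Every edge of $\XX$ crosses exactly one of them.

\begin{lem}\label{lem:hyp}
For every $M$ there is $E$ with the following property. Let each of $\alpha,\alpha'$ be a cell or a geodesic of $\XX$ of length at most $M\ell$, and suppose that $\dist(\alpha,\alpha')\le M\ell$.
\begin{enumerate}[label=(\alph*)]
\item Among the positions of $\alpha$ whose hyperplane is crossed by $\alpha'$, all but at most $E$ are within $E$ of $\alpha'$.
\item At most $E$ positions of $\alpha$ cross the same hyperplane as another position of $\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
For (b), put $\alpha'=\alpha$. Cut both paths into boundedly many pieces of length at most $\eps\ell/2$, and fix a piece $\pi$ of $\alpha$ and a piece $\pi'$ of $\alpha'$. If two edges cross the same hyperplane of $\XX$, then they have lifts crossing a common hyperplane. These lifts are joined by a geodesic in its carrier, whose projection we call a \emph{connector}. By Proposition~\ref{prop:qg}, a piece crosses each hyperplane at most once, and connectors from $\pi$ to $\pi'$ have length $O(\ell)$. It is enough to bound the number of exceptional hyperplanes.

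We first show that only $O(1)$ hyperplanes have a connector from $\pi$ to $\pi'$ of length at least $\ell/10$. Fix one such connector $\sigma_0$. Any other one, $\sigma$, forms a polygon with $\sigma_0$ and subpaths of $\pi$ and $\pi'$. Take an $(E_1,\eps/8)$-filling of it. By Lemma~\ref{lem:cover}, the listed cells belong to $\cl_{E_1}(\pi\cup\pi')$, which does not depend on $\sigma$. Some band contains at least $\ell/(40E_1)$ consecutive positions of $\sigma$. By Lemma~\ref{lem:track}(a), it does not join $\sigma$ to itself. So it joins $\sigma$ to $\sigma_0$, $\pi$, $\pi'$ or a cell of the closure. Mark points along these paths at spacing $\ell/(100E_1)$. There are $O(1)$ marked points, and $\sigma$ passes within $E_1+1$ of one of them. This leaves $O(1)$ hyperplanes.

Now fix a lift $\tilde\pi$ of $\pi$. By \eqref{eq:girth}, all connectors of length less than $\ell/10$ lead from $\tilde\pi$ to the same lift $\tilde\pi'$ of $\pi'$. By tree approximation, there are two points of $X$ and a constant $C$ with the following property: every geodesic to $\tilde\pi'$ from a point of $\tilde\pi$ farther than $C$ from $\tilde\pi'$ passes within $C$ of one of the two points. So, with $O(1)$ further exceptions, the positions in question lift to within $C+1$ of $\tilde\pi'$. This proves (a).

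In case (b), for a non-exceptional position, \eqref{eq:girth} shows that $\tilde\pi$ and $\tilde\pi'$ lie on a single geodesic lifting a part of $\alpha$. A geodesic crosses no hyperplane twice, so there is no such position.
\end{proof}

\section{Walls in the quotient}\label{sec:walls}

\subsection{Construction of the walls}
We will divide the positions of each cell $f$ into a set $A_f$ of \emph{discarded} positions and a set of pairs, called \emph{links}. Once this has been done for $f$, we say that a set $Q$ of positions \emph{saturates} $f$ if
\[
|A_f\setminus Q|+|\{\text{links of $f$ disjoint from }Q\}|\le\eps\ell .
\]
There are $\frac12(\lambda(f)-|A_f|)$ links. So if $Q$ saturates $f$ and contains both ends of $J$ links, then
\begin{equation}\label{eq:sat}
|Q|\ge\tfrac12\lambda(f)+\tfrac12|A_f|+J-\eps\ell .
\end{equation}
A family is \emph{$E$-saturated on $Y$} if each of its cells is saturated by a set that is $E$-covered by $Y$ and the other cells of the family. Such a family is $E$-supported on $Y$, and a union of such families is again one. Let $\cD_E(Y)$ be the largest $E$-saturated subfamily of $\cl_E(Y)$.

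We now fix a parameter $E_0$. By Proposition~\ref{prop:qg}, an $E$-track with endpoints on one cell can be closed up, along that cell, to a polygon with at most $M_0$ sides, where $M_0$ does not depend on $E$. Let $E_0\ge 2/\eps$ be at least as large as the constant of Proposition~\ref{prop:fill} for $(M_0,\eps/8)$ and the constant of Lemma~\ref{lem:hyp} for $M=2/\eps$.

\begin{defin}\label{def:links}
We define the links of $f$ by induction on $|\cl_{E_0}(f)|$. By Lemma~\ref{lem:order}, the cells of $\cl_{E_0}(f)$ already have links, so $\cD(f)=\cD_{E_0}(f)$ is defined. Consider the equivalence relation on hyperplanes of $\XX$ generated by identifying the hyperplanes at the two ends of each link of each cell in $\cD(f)$. It divides the positions of $f$ into classes. Keep one position from each class of odd size, and let $A_f$ consist of all the other positions. As $\lambda(f)$ is even, we have kept an even number of positions, say $t_1,\dots,t_{2q}$ in cyclic order. The links of $f$ are the pairs $\{t_i,t_{i+q}\}$.
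\end{defin}

Since $\Gamma$ acts freely on the cells, we can make these choices equivariantly. Let $\cW$ be the graph whose vertices are the hyperplanes of $\XX$ and whose edges are the links. To each component of $\cW$ we associate the set of edges of $\XX$ that cross its hyperplanes.

These sets are walls. Indeed, fix one of them. A path in $X$ from $x$ to $nx$, where $n\in N$, projects to a closed path in $\XX$. The parity of the number of its edges in the set defines a homomorphism $N\to\mathbb{Z}/2\mathbb{Z}$. Each class in Definition~\ref{def:links} has an even number of discarded positions, and the other positions are paired by links. So every cell has an even number of positions in the set, and the homomorphism is trivial. From now on, \emph{wall} means one of these walls.

A discarded position of $f$ shares its hyperplane with another position of $f$ or with a cell of $\cD(f)$. By Lemma~\ref{lem:hyp},
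\begin{equation}\label{eq:discard}
\text{all but $O(1)$ positions in $A_f$ are within $E_0$ of a cell of $\cD(f)$.}
\end{equation}
An arc between the two ends of a link contains one end of every other link, and so does the complementary arc. By \eqref{eq:discard}, such an arc is $E_0$-balanced. Hence a path in $\cW$ whose links belong to distinct cells gives an $E_0$-track, whose flat segments lie in the carriers of the hyperplanes visited. The track can begin and end at any edges crossing the first and the last hyperplane.

\begin{lem}\label{lem:capture}
Let $Y$ be a cell and $E=E_0$. Alternatively, let $Y$ be a geodesic of length at most $M\ell$, and let $E\ge E_0$ be large in terms of $M$. Consider a path in $\cW$ between hyperplanes crossed by $Y$, whose links belong to distinct cells other than $Y$. Then all these cells lie in $\cD_E(Y)$.
\end{lem}

\begin{proof}
Close up the corresponding track along $Y$. By the choice of $E$, the resulting polygon has an $(E,\eps/8)$-filling. Let $\cF$ consist of the listed cells, the cells $f$ of the track, and the cells in their families $\cD(f)$. If $Y$ is a cell, omit it from $\cF$.

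We claim that $\cF$ is $E$-saturated on $Y$. For a cell $f$ of the track, the set $I_f$ of Lemma~\ref{lem:cover} meets all links but at most one, and $A_f$ is covered by \eqref{eq:discard}. Any other listed cell is almost entirely covered, by the same lemma. The cells of $\cD(f)$ are already saturated by means of $f$ and each other. This proves the claim. As $\cF$ has bounded size, it lies in $\cl_E(Y)$, and hence in $\cD_E(Y)$.
\end{proof}

\begin{prop}\label{prop:once}
The links of a simple path in $\cW$ belong to distinct cells. Consequently, the walls are quasi-convex.
\end{prop}

\begin{proof}
Consider a shortest simple path that uses a cell $f$ twice. Its first and last edges are different links of $f$, and its other edges belong to distinct cells other than $f$. The middle part, which may be a single vertex, joins the hyperplanes of two different kept positions of $f$. By Lemma~\ref{lem:capture}, it uses only cells of $\cD(f)$. So the two positions are in the same class, contrary to Definition~\ref{def:links}.

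Any two edges of a wall are therefore joined by an $E_0$-track, which stays within $\ell$ of the wall. Proposition~\ref{prop:qg} gives quasi-convexity.
\end{proof}

\subsection{Counting separating walls}
Let $\#(x,y)$ be the number of walls separating the vertices $x$ and $y$. It remains to establish two estimates.

\begin{prop}\label{prop:sep}
Fix $M$. If $\dist(x,y)\le M\ell$, then $\#(x,y)\ge4\eps\dist(x,y)-\ell$.
\end{prop}

\begin{prop}\label{prop:pack}
There is a constant $C_1$ such that, for every geodesic $\gamma$ in $\XX$ and every vertex $y$ of $\gamma$, at most $C_1\ell$ walls contain edges of $\gamma$ on both sides of $y$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:general}, using Propositions~\ref{prop:sep} and~\ref{prop:pack}]
Let $y$ lie on a geodesic $[x,z]$. By Proposition~\ref{prop:pack}, at most $C_1\ell$ walls separate $y$ from both $x$ and $z$. So
\[
\#(x,z)\ge\#(x,y)+\#(y,z)-2C_1\ell .
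\]
Choose an integer $M$ with $4\eps M\ge2C_1+2$. By Proposition~\ref{prop:sep}, extending a geodesic by $M\ell$ edges increases the number of separating walls by at least $\ell$. Together with Proposition~\ref{prop:once}, this verifies the hypotheses of Theorem~\ref{thm:Sageev}. We have already seen that $\Gamma$ is non-elementary hyperbolic.
\end{proof}

For Proposition~\ref{prop:sep} we need to know that few links return directly to a geodesic.

\begin{lem}\label{lem:single}
Fix $E$. For every geodesic $\gamma$ and every cell $f$, at most $\frac12|A_f|+\frac12\eps\ell$ links of $f$ have both ends within $E$ of $\gamma$.
\end{lem}

\begin{proof}
Write $\lambda=\lambda(f)$ and $\eta=\eps/20$. We may assume that both endpoints of $\gamma$ are within $E+1$ of $f$, so that $|\gamma|\le\frac\lambda2+O(1)$. Join them to $f$, and close up along the shorter arc $\alpha$. This polygon has length at most $\ell+O(1)$. Take an $(E',\eta)$-filling with $E'\ge E$. By \ref{F3}, it lists at most one cell.

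We claim that all but $4\eta\ell$ of the positions of $f$ within $E$ of $\gamma$ lie in one arc of length at most $\frac\lambda2+4\eta\ell$. If no cell is listed, the polygon lifts to $X$, so $\gamma$ stays at a bounded distance from $\alpha$, and the claim follows from \eqref{eq:girth}.

Suppose that the listed cell is $f$. By Lemma~\ref{lem:cover}, all but $2\eta\ell$ positions of $f\setminus\alpha$ are at a bounded distance from $\gamma$. This arc has length at least $\frac\lambda2$. By Proposition~\ref{prop:sparse}(a), at most $\frac\lambda2+2\eta\ell$ positions of $f$ are that close to $\gamma$. So the claim holds for the arc $f\setminus\alpha$.

Suppose that the listed cell is $f'\ne f$. As $\gamma$ is geodesic, at most $\frac12\lambda(f')+O(1)$ of its positions are paired with $f'$. So at least $\frac12\lambda(f')-2\eta\ell$ positions of $f'$ are paired with $\alpha$. Proposition~\ref{prop:sparse}(b) gives
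\[
\lambda(f')-4\eta\ell\le2\beta(f)+2\beta(f')+\eta\ell\le\lambda(f')-(1-4d)\ell+\eta\ell,
\]
which is false. This proves the claim.

An arc with $m$ positions contains at most $\max\left(0,\,m-\frac12(\lambda-|A_f|)\right)$ whole links. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
Let $\gamma$ be a geodesic from $x$ to $y$, and put $U=\#(x,y)$. By Lemma~\ref{lem:hyp}(b), $\gamma$ crosses $|\gamma|-O(1)$ hyperplanes exactly once. In each component of $\cW$, pair up these hyperplanes, leaving out at most one, and join the pairs by paths. Choose the pairing and the paths to minimise the total length. Then the paths are simple and have no links in common. Their number $n$ satisfies
\begin{equation}\label{eq:n}
2n\ge|\gamma|-U-O(1).
\end{equation}
By Proposition~\ref{prop:once} and Lemma~\ref{lem:capture}, all their links belong to cells of the bounded family $\cD=\cD_E(\gamma)$. In particular, $2n\le\ell|\cD|$.

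For $f\in\cD$, let $J_f$ be the number of links of $f$ used by the paths. Let $j_f$ be the number of those that form a whole path. Every other path has at least two links, so $\sum(J_f+j_f)\ge2n$.

Each end of a used link shares its hyperplane with $\gamma$ or with another cell of $\cD$. By Lemma~\ref{lem:hyp}(a), all but $O(1)$ of these ends are at a bounded distance from $\gamma$ or from that cell. Add those ends to a covered set saturating $f$. The result $Q_f$ is $E'$-covered by $\gamma$ and the other cells, for some constant $E'$. Lemmas~\ref{lem:hyp}(a) and~\ref{lem:single} also give $j_f\le\frac12|A_f|+\eps\ell$. So \eqref{eq:sat} yields
\[
|Q_f|\ge\tfrac12\lambda(f)+j_f+J_f-2\eps\ell-O(1).
\]
Summing over $\cD$ and applying Proposition~\ref{prop:sparse}(c), we obtain $2n+8\eps\ell|\cD|\le|\gamma|+\eps\ell$. Hence $(1+8\eps)\,2n\le|\gamma|+\eps\ell$. Since $8\eps\le1$, inequality \eqref{eq:n} now gives $U\ge4\eps|\gamma|-\ell$.
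\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pack}]
Let $\gamma_0$ be the part of $\gamma$ within $M\ell$ of $y$, where the integer $M$ is chosen below. At most $2M\ell$ walls contain an edge of $\gamma_0$. Let $W$ be any other wall with edges of $\gamma$ on both sides of $y$. If there is one, then $|\gamma_0|=2M\ell$.

By Propositions~\ref{prop:once} and~\ref{prop:qg}, these edges are joined by a track of $W$, at Hausdorff distance $O(\ell)$ from the part of $\gamma$ between them. So it has a subtrack $\tau$ whose endpoints are joined to those of $\gamma_0$ by two geodesics of total length at most $C_2\ell$. Here $C_2\ge1$ does not depend on $M$, and $|\tau|\ge(2M-C_2)\ell$. Lemma~\ref{lem:track}(b) gives a constant $E'$ and a bounded family $\cF(W)$, which is supported on $\gamma_0$ and the two geodesics.

Choose such walls $W_1,W_2,\dots$ for as long as possible, subject to the following rule. No hyperplane of $W_i$ may have its carrier within $E'$ of $\gamma_0$, or of a cell in $\cF(W_j)$ with $j<i$. Then the subfamily $\cF'$ that Lemma~\ref{lem:track}(b) gives for $W_i$ is disjoint from the earlier families, and $|Y'|\le C_2\ell$. Thus
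\[
2M-C_2\le5|\cF'|+4C_2+1 .
\]
Choose $M$ so large that this forces $|\cF'|\ge C_2/\eps$.

After $i\le M+1$ steps, the union of the families has bounded size and contains at least $iC_2/\eps$ cells. It is supported on paths of total length at most $(2M+iC_2)\ell$. By \eqref{eq:size}, $9iC_2\le2M+iC_2+\eps$. So the process stops after at most $M$ steps. At that point every wall under consideration has a hyperplane whose carrier comes within $E'$ of a fixed set of $O(\ell)$ vertices. There are $O(\ell)$ such hyperplanes.
\end{proof}

\section{Overlaps of random relators}\label{sec:count}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
By \eqref{eq:spread}, a.a.s.\ $1\notin R$. The numbers $\rho_i$ and $\omega_i$ depend only on $r_1,\dots,r_i$, $T$ and $\cC_0$. By summation by parts, after replacing $\eta$ by $\eta/E$, it suffices to treat the case where all $m_i$ equal $1$. We fix $k$ and the lengths $\lambda_i=\lambda(r_i)$, which determine $\beta_i=\beta(r_i)$. We then count the tuples of classes such that, for some $T$ and $\cC_0$,
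\begin{equation}\label{eq:bad}
\sum(\rho_i+\kappa\omega_i)>\sum\beta_i+\eta\ell .
\end{equation}

Cut each $p_i$ into boundedly many pieces of length at most $s=\eta\ell/(8E^3)$. We give each piece a \emph{weight}.
\begin{itemize}
\item The weight is $1$ if a single pair $(j,h)$ witnesses a repeated position before the piece and one after it.
\item Otherwise, the weight is $\kappa$ if a single member of $\cC_0$ is within $E$ of a position before the piece and of one after it.
\item Otherwise, the weight is $0$.
\end{itemize}
For each triple $(i,j,h)$, all but at most two of the pieces containing positions that it witnesses have weight $1$. A similar statement holds for each $i$ and each member of $\cC_0$. So \eqref{eq:bad} implies that the sum of the lengths of the pieces, multiplied by their weights, exceeds $\sum\beta_i+\eta\ell-4E^3s=\sum\beta_i+\frac12\eta\ell$. There are boundedly many assignments of weights, and we fix one.

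We reveal the endpoints of the pieces in order, first along $p_1$, then along $p_2$, and so on. The action on $X$ is free, so these vertices determine the tuple. At each stage, the parts of the paths already passed lie within $O(1)$ of geodesics between revealed vertices. A vertex at a bounded distance from these parts is thus one of $O(\ell)$ candidates.

Consider a piece $p_i[t_0,t_1]$ of length $m$ and weight $w$, now parametrised by its vertices. We claim that there are at most $\ell^{O(1)}e^{(1-w)bm}$ choices for $p_i(t_1)$. For $w=0$ this is \ref{H1}. For $w=\kappa$, quasi-convexity places both endpoints within $O(1)$ of a member of $\cC$. Only $O(1)$ members come that close to $p_i(t_0)$, and each leaves $O(e^{(1-\kappa)bm})$ choices.

Let $w=1$, with witness $(j,h)$. Geodesics with close endpoints stay close. So, with $\approx$ denoting bounded distance,
\[
p_i(t)\approx hp_j(u(t))\quad\text{for }t_0\le t\le t_1,\qquad\text{where }u(t)=u_0\pm(t-t_0).
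\]
If $j=i$, then $u(t)\le t+O(1)$ on the piece, because this holds at the two witnessing positions and $u$ is affine. In all cases $p_j(u_0)$ is close to a part already passed. As $h$ sends this vertex close to $p_i(t_0)$, there are $O(\ell)$ choices for $h$.

Put $v=t_0-u_0$. If $j<i$, or the sign is negative, or $v\ge m$, then $p_j(u(t_1))$ is also close to a part already passed. This leaves $O(\ell^2)$ choices for $p_i(t_1)$. In the remaining case, $j=i$, $h\ne1$ and $u(t)=t-v$ with $-O(1)\le v<m$. Let $z=p_i(t_1-\max(v,0))$. The points $h^{-1}z$, $z$ and $hz\approx p_i(t_1)$ lie along $p_i$ in this order, up to a bounded error. So $(h^{-1}z\,|\,hz)_z=O(1)$. By \ref{H3}, the vertex $p_i(t_1)$ is within $O(1)$ of an axis of $h$. It is also at distance $m$ from $p_i(t_0)$, which leaves $O(\ell)$ choices for each $h$. This proves the claim.

It follows that at most $\ell^{O(1)}\exp\left(b\sum(\lambda_i-\beta_i)-\frac12b\eta\ell\right)$ tuples satisfy \eqref{eq:bad}. By \eqref{eq:spread}, the probability that $R$ contains one of them is at most $\ell^{O(1)}e^{-b\eta\ell/2}$. Summing over $k$ and the lengths completes the proof.
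\end{proof}

\section{Quotients of surface and 3-manifold groups}\label{sec:mfd}

We use the following approximation theorem, due to Futer and Wise for surfaces and to Brody and Reyes for 3-manifolds. In the latter case the hyperplanes come from the nearly geodesic surfaces of Kahn and Markovic \cite{KM}. We write $|g|_{\mathbb{H}}$ for the displacement of the base point of $\mathbb{H}^n$.

\begin{thm}[\cite{FW,BR}]\label{thm:approx}
Let $H$ be as in Theorem~\ref{thm:mfd}, and let $\mu>1$. There are a geometric action of $H$ on a CAT(0) cube complex and constants $\sigma,C>0$ such that the displacement $|g|$ in its 1-skeleton satisfies
\[
\mu^{-1}\sigma|g|_{\mathbb{H}}-C\le|g|\le\mu\sigma|g|_{\mathbb{H}}+C\qquad\text{for all }g\in H.
\]
If $n=2$, the hyperplane stabilisers are cyclic. If $n=3$, they are quasi-convex subgroups whose limit sets are $\mu$-quasicircles.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:mfd}]
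Part (ii) is a case of Theorem~\ref{thm:T}. Let $d<\frac14$, and apply Theorem~\ref{thm:approx} with $\mu$ close to $1$. The growth rate of $H$ in $\mathbb{H}^n$ is $n-1$, so
\[
\mu^{-1}(n-1)\le\sigma b\le\mu(n-1).
\]
If $n=2$, then $a=0$. If $n=3$, the growth rate of a hyperplane stabiliser in $\mathbb{H}^3$ equals the Hausdorff dimension of its limit set \cite{Sul}. This dimension tends to $1$ as $\mu\to1$ \cite{Ast}, so $\limsup_{\mu\to1}a/b\le\frac12$. In both cases $d_0\to\frac14$ as $\mu\to1$.

The set $\Omega=\{g:|g|_{\mathbb{H}}\le\ell\}$ lies in the cubical ball of radius $\ell'=\lceil\mu\sigma\ell+C\rceil$, and
\[
(n-1)\ell\le b\ell'\le\mu^2(n-1)\ell+O(1).
\]
So there are at most $e^{db\ell'}$ relators. Moreover, $|\Omega|\ge e^{(1-\theta)b\ell'}$ for $\theta=1-\mu^{-3}$ and large $\ell$. For $\mu$ close enough to $1$ we have $d+\theta<d_0$. By Corollary~\ref{cor:subset}, the quotient is a.a.s.\ non-elementary hyperbolic and cubulated. It is then virtually special by \cite{Agol}.
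\end{proof}

\end{document}
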